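\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\epsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title[Prime number theorems beyond hyperbolicity]{Prime number theorems and holonomies for rational maps with a gap at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the periodic orbits of a rational map by multiplier, and prove equidistribution of their holonomies, both with a power saving. Hyperbolicity is replaced by the condition that a critical exponent at infinity be smaller than the hyperbolic dimension. This condition is necessary as well as sufficient for the localized form of the count. We verify it for topological Collet--Eckmann maps, for geometrically finite maps, and under the summability condition of Graczyk and Smirnov. For a generic parameter in the boundary of the Mandelbrot set the count is infinite.
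\end{abstract}

\maketitle

\section{Introduction}

A power saving in the prime number theorem would amount to a zero-free strip for the Riemann zeta function. For hyperbolic rational maps, with periodic orbits in place of primes, Oh and Winter \cite{OW} found such a strip. Our aim is to determine how far their theorem extends when the Julia set contains critical or parabolic points.

Let $f$ be a rational map of degree at least two, with Julia set $J$ and hyperbolic dimension $\delta$. A \emph{cycle} will mean a primitive repelling periodic orbit, and $\cP$ is the set of cycles. Only finitely many periodic orbits are not repelling. We write $\lambda(\gamma)$ for the multiplier of $\gamma\in\cP$, $\hol(\gamma)=\lambda(\gamma)/|\lambda(\gamma)|$ for its holonomy, and
\[N_t=\#\{\gamma\in\cP:|\lambda(\gamma)|<t\},\qquad \Li(t)=\int_2^t\frac{du}{\log u}.\]
The map is \emph{exceptional} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or to $\pm$ a Chebyshev polynomial. For these maps all but finitely many $|\lambda(\gamma)|$ are powers of a single number, so $N_t\not\sim\Li(t^\delta)$.

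A point $x\in\gamma$ is \emph{$r$-thick} if every branch of $f^{-n}$, $n\geq1$, that follows $\gamma$ backwards from $x$ is defined on the spherical ball $B(x,r)$. Let $\nu_r(\gamma)$ be the number of such points. The \emph{exponent} of a set $\mathcal Q\subset\cP$ is the infimum of the $s>0$ with $\sum_{\mathcal Q}|\lambda(\gamma)|^{-s}<\infty$. The \emph{critical exponent at infinity} is
\[\delta_\infty=\inf_{r,\kappa>0}\big(\text{exponent of }\cP(r,\kappa)\big)\in[0,\infty],\]
where $\cP(r,\kappa)=\{\gamma:\nu_r(\gamma)\le\kappa\log|\lambda(\gamma)|\}$. These sets decrease with $r$ and $\kappa$. They play the role of closed geodesics that spend almost all their time outside a compact set. For a hyperbolic map they are eventually empty.

\begin{theorem}\label{main}
Let $f$ be non-exceptional with $\delta_\infty<\delta$. There is $\e>0$ with the following properties.
\begin{enumerate}
\item $N_t=\Li(t^\delta)+O(t^{\delta-\e})$.
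\item If $J$ is not contained in a circle, then, uniformly over arcs $I\subset S^1$ of normalized length $|I|$,
\[\#\{\gamma\in\cP:|\lambda(\gamma)|<t,\ \hol(\gamma)\in I\}=|I|\Li(t^\delta)+O(t^{\delta-\e}).\]
\end{enumerate}
\end{theorem}

Part (2) implies the same estimate for test functions of bounded variation. Let $\cC$ be the set of critical points in $J$, let $q_*$ be their largest local degree, and put $D_n=\min_{c\in\cC}|(f^n)'(f(c))|$.

\begin{theorem}\label{classes}
We have $\delta_\infty<\delta$ in each of the following cases.
\begin{enumerate}
\item $f$ is topological Collet--Eckmann. Here $\delta_\infty=0$.
\item $f$ is geometrically finite, that is, the postcritical closure meets $J$ in a finite set. Parabolic points are allowed.
\item Each critical point outside $J$ is attracted to an attracting orbit, and $\sum_nD_n^{-\alpha}<\infty$ for some $0<\alpha<\delta/(\delta+q_*)$. Here $\delta_\infty\le\alpha q_*/(1-\alpha)$.
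\end{enumerate}
\end{theorem}

In all three cases $\delta$ is the Hausdorff dimension of $J$ \cite{PRL,Mc,GS}. Theorem \ref{main} thus applies to every non-exceptional postcritically finite map. It applies to $z^2+c$ for Lebesgue almost every real $c$ \cite{Ly,AM}, and for almost every $c$ in the boundary $\partial\mathbf M$ of the Mandelbrot set with respect to harmonic measure \cite{GSw,Sm}. It also applies to the Fibonacci quadratic polynomial, which is not Collet--Eckmann but satisfies (3) for every $\alpha>0$ \cite{LM}.

One would most like to have Theorem \ref{main} for every non-exceptional map. That statement is false.

\begin{proposition}\label{false}
For a residual set of $c\in\partial\mathbf M$, the map $z^2+c$ has $N_2=\infty$.
\end{proposition}

Moreover our hypothesis is exactly the right one for the localized count. For a disc $B$ and an open set $U\subset B$, let $N_t(U,B)$ be the number of cycles with $|\lambda(\gamma)|<t$ having a point $x\in U$ at which all the inverse branches along $\gamma$ extend to $B$.

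\begin{theorem}\label{iff}
For non-exceptional $f$ the following are equivalent.
\begin{enumerate}
\item $\delta_\infty<\delta$.
\item There is a disc $B$ meeting $J$ such that, for every open $U\subset B$ meeting $J$, both $N_t$ and $N_t(U,B)$ are $\Li(t^\delta)+O(t^{\delta-\e})$ for some $\e>0$.
\end{enumerate}
\end{theorem}

We do not know whether the estimate for $N_t$ alone forces $\delta_\infty<\delta$, and we obtain no explicit value of $\e$.

For hyperbolic maps Theorem \ref{main} is due to Oh and Winter \cite{OW}, with $C^4$ test functions. Naud \cite{Na} had treated $z^2+c$ with $c<-2$. Pollicott and Urba\'nski \cite{PoU} proved asymptotic counts without error term for countable conformal systems, including parabolic rational maps. Li and Zheng \cite{LZ} obtained power savings for expanding Thurston maps, with orbits ordered by a H\"older weight rather than by the multiplier. They announce work of Li and Rivera-Letelier on the weight $\log|f'|$ for non-uniformly expanding maps. We have not seen that work, and it may overlap with case (1) of Theorem \ref{classes}. The condition $\delta_\infty<\delta$ is modelled on strong positive recurrence for geodesic flows \cite{ST}.

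The counting estimates come from the twisted zeta functions
\[\zeta(s,\ell)=\prod_{\gamma\in\cP}\big(1-\hol(\gamma)^\ell|\lambda(\gamma)|^{-s}\big)^{-1},\qquad \ell\in\mathbb Z.\]
Throughout the paper, \emph{if $J$ lies in a circle then only $\ell=0$ is considered}.

\begin{theorem}\label{zeta}
Let $f$ be non-exceptional with $\delta_\infty<\delta$. There is $\e>0$ such that every $\zeta(s,\ell)$ is analytic and non-vanishing on $\Re s>\delta-\e$, except for a simple pole of $\zeta(s,0)$ at $\delta$.
\end{theorem}

\subsection{On the proof of Theorem \ref{main}}
We keep the scheme of \cite{Do,PS,Na,OW}, but there is no finite Markov partition and no doubling property to work with.
\begin{enumerate}
\item A conformal measure shows that few cycles are often thick and yet avoid a given open set. This reduces the count to a countable iterated function system on one disc (Section \ref{s2}). We use a variant of the nice sets of Rivera-Letelier \cite{RL,PRL}.
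\item Rigidity theorems of Ritt and of Eremenko and van Strien supply the oscillation (Section \ref{s3}).
\item The limit set may concentrate near a curve at some scales. A large deviation estimate shows that such scales are rare, and a supermartingale replaces doubling (Section \ref{s4}). Large deviations serve a similar purpose for cusped hyperbolic manifolds in \cite{LPS}. See \cite{ARW} for another way around doubling, for finite systems.
\item Section \ref{s5} deduces the counting theorems. Section \ref{s6} proves Theorem \ref{classes} and Proposition \ref{false}.
\end{enumerate}

\section{Rational maps, inducing and Ruelle operators}\label{s2}

\subsection{Inverse branches}
Distances and derivatives are spherical, except in the coordinate disc $\Delta_4$ chosen below. Positive constants $c,C$ may change from line to line. A \emph{branch of order $n$} on a disc is a holomorphic map $\varphi$ with $f^n\varphi=\mathrm{id}$. Two branches of the same order on a disc either coincide or have disjoint images. We use the following standard facts; see \cite{Mi,PU}.

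\smallskip
\noindent\textbf{Koebe.} There is $r_*>0$ such that, for a branch $\varphi$ on $B(x,r)$ with $r\le r_*$, the function $|\varphi'|$ is at most $C/r$ and varies by a factor at most $C$ on $B(x,r/2)$. For $t\le r/2$, the set $\varphi(B(x,t))$ lies between the balls about $\varphi(x)$ of radii $C^{\pm1}t|\varphi'(x)|$. (A branch omits every periodic orbit disjoint from its domain, which reduces this to the planar theorem.) In particular, if $\varphi$ omits a point $z$, then
\begin{equation}\label{omit}
\varphi(B(x,r/2))\subset B\big(\varphi(x),C\dist(\varphi(x),z)\big).
\end{equation}

\noindent\textbf{Shrinking.} On a small disc meeting $J$, the derivatives of the branches of order $n$ tend to $0$ as $n\to\infty$, uniformly on compact subsets and in the choice of branch.

\smallskip
\noindent\textbf{Dimension.} The number $\delta\in(0,2]$ is the supremum of the dimensions of the transitive expanding repellers in $J$. By Bowen's formula, $\cP$ therefore has exponent at least $\delta$. There is also a $\delta$-conformal probability measure $\m$ on $J$ \cite{DU,Pr1}. It satisfies $\m(\varphi(E))=\int_E|\varphi'|^\delta d\m$ for branches $\varphi$, and it charges every open set meeting $J$.

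\smallskip
Choose a repelling periodic point $z_*$ whose orbit is disjoint from the forward orbits of the critical points. Choose a small disc about $z_*$ that is contracted to $z_*$ by the local inverse of the return map. Take a M\"obius coordinate centred at a non-periodic point of $J$ such that $\Delta_4$ lies in this disc, where $\Delta_t=\{|z|<t\}$. If $J$ lies in a circle, we make that circle the extended real line. The preimages of $z_*$ are dense in $J$ and none is critical. Hence
\begin{equation}\label{access}
\begin{gathered}
\text{every open set meeting $J$ contains the images}\\
\text{of branches on $\Delta_3$ of arbitrarily large order.}
\end{gathered}
\end{equation}

\subsection{Cutting cycles into arcs}
Fix $r\le r_*$. Let $r'<r/10$ be so small that every branch on a ball $B(x,r)$ maps $B(x,2r')$ onto a set of diameter less than $r/4$. Cover $J$ by finitely many balls $B_i=B(z_i,r')$ with $z_i\in J$. An \emph{arc} is a pair $(i,\theta)$, where $\theta$ is a branch on $B(z_i,r/2)$.

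Let $x_1,\dots,x_k$ be $r$-thick points of $\gamma$, listed in backward cyclic order. Choose $B_{i_j}\ni x_j$, and let $\theta_j$ be the branch along $\gamma$ from $x_j$ to $x_{j+1}$. We say that $\gamma$ is \emph{cut} into the arcs $(i_j,\theta_j)$.

\begin{lemma}\label{cut}
For a set $\mathcal E$ of arcs and $0<s\le2$, the sum of $|\lambda(\gamma)|^{-s}$ over the cycles that can be cut into $k$ arcs of $\mathcal E$ is at most $\big(C\sum_{\mathcal E}|\theta'(z_i)|^s\big)^k$.
\end{lemma}

\begin{proof}
By Koebe, $|\lambda(\gamma)|^{-1}\le C^k\prod_j|\theta_j'(z_{i_j})|$. It remains to see that the arcs determine $\gamma$. Extend the indices periodically. The branch $\Theta_j$ along $\gamma$ from $x_1$ to $x_{j+1}$ maps $B_{i_1}$ into $B(x_{j+1},r/4)$, which lies in the domain of $\theta_{j+1}$. So $\Theta_j=\theta_j\cdots\theta_1$ on $B_{i_1}$. If another cycle, cut at points $\tilde x_j$, gives the same arcs, then every $\Theta_{jk}$ fixes both $x_1$ and $\tilde x_1$. Shrinking gives $x_1=\tilde x_1$.
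\end{proof}

For an open set $U\subset\Delta_2$, a \emph{$U$-passage} of $\gamma$ is a point of $\gamma\cap U$ at which all the branches along $\gamma$ extend to $\Delta_2$.

\begin{proposition}\label{avoid}
Suppose that $\delta_\infty<\delta$, and let $U\Subset\Delta_2$ be an open set meeting $J$. The cycles with at most one $U$-passage have exponent less than $\delta$.
\end{proposition}

\begin{proof}
Choose $r,\kappa$ so that $\cP(r,\kappa)$ has exponent less than $\delta$ and every $U$-passage is $r$-thick. Choose $j_0\ge1$ so that branches on $\Delta_3$ of order at least $j_0$ map $\Delta_2$ onto sets of diameter less than $r$. An arc $(i,\theta)$ of order $n$ is \emph{avoiding} if, for some $x\in B_i$, there is no $j\in[j_0,n)$ such that $f^j\theta(x)\in U$ and a branch of order $j$ on $\Delta_3$ sends $f^j\theta(x)$ to $\theta(x)$.

If a cycle is cut at thick points that include all its $U$-passages, then all its arcs are avoiding. Indeed, take for $x$ the cut point. A branch as in the definition would map $\Delta_2$ into $B(\theta(x),r)$. Since $\theta(x)$ is $r$-thick, $f^j\theta(x)$ would be a $U$-passage strictly between two consecutive cut points.

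We claim that
\begin{equation}\label{holes}
\sum_{(i,\theta)\text{ avoiding}}|\theta'(z_i)|^\delta<\infty.
\end{equation}
Take a disc $U'\Subset U$ meeting $J$. By \eqref{access} there are branches $\alpha_i:\Delta_3\to B_i$ of orders $a_i\ge j_0$. The set $W(i,\theta)=\theta\alpha_i(U')$ has measure at least $c|\theta'(z_i)|^\delta$, so it suffices to show that these sets have bounded overlap. They are disjoint when $i$ and the order of $\theta$ are fixed. Suppose that $W(i,\theta)$ meets $W(\tilde\imath,\tilde\theta)$, where the orders satisfy $\tilde n\ge n+L_0$, and put $j=n+a_i$. If $L_0$ is large, then $j<\tilde n$, and the set $f^j\tilde\theta(B_{\tilde\imath})$, which meets $U'$, lies in $U$ by shrinking. The branches $\tilde\theta$ and $\theta\alpha_i\circ f^j\tilde\theta$ on $B_{\tilde\imath}$ have the same order and agree at a point, so they coincide. Thus $(\tilde\imath,\tilde\theta)$ is not avoiding. This proves \eqref{holes}.

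Choose $L$ so that the part of \eqref{holes} with order at least $L$ is at most $1/(2C)$, with $C$ from Lemma \ref{cut}. Let $\gamma\notin\cP(r,\kappa)$ have at most one $U$-passage. If $\nu_r(\gamma)<L$, then $\gamma$ has a thick point and a bounded multiplier, and by shrinking there are finitely many such cycles. Otherwise $\gamma$ can be cut into $k=\lfloor\nu_r(\gamma)/L\rfloor$ avoiding arcs of order at least $L$, and $\log|\lambda(\gamma)|\le L(k+1)/\kappa$. By Lemma \ref{cut} the sum of $|\lambda(\gamma)|^{-\delta+\e}$ over these cycles is at most $\sum_k2^{-k}e^{\e L(k+1)/\kappa}$, which is finite for small $\e$.
\end{proof}

\subsection{The induced system}\label{induce}
The construction here needs no hypothesis on $f$. Put $Y=\overline{\Delta_{1/2}}$. A \emph{return} is a branch $\varphi$ on $\Delta_1$ of positive order such that $\varphi(\Delta_{3\rho})$ meets $\Delta_{3\rho}$. Since $0$ is not periodic, all returns have large order when $\rho$ is small. By shrinking we can therefore fix $\rho<1/24$ so that every return satisfies $|\varphi'|\le1/20$ on $Y$, and every return that extends to $\Delta_2$ maps $\Delta_1$ into $\Delta_{1/4}$.

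A branch $\varphi$ on $\Delta_1$ of order $n\ge1$ is \emph{good} if each $f^j\varphi$, $0\le j<n$, that is a return maps $\Delta_1$ into $\Delta_{1/4}$. If $\varphi$ is good, so is each such $f^j\varphi$. Every branch of positive order that extends to $\Delta_2$ is good.

\begin{lemma}\label{nice}
There is an open set $\Delta_\rho\subset V\subset\Delta_{3\rho/2}$ such that, for good $\varphi$, if $\varphi(V)$ meets $V$ then $\varphi(\Delta_{2\rho})\subset V$.
\end{lemma}

\begin{proof}
Let $O_n$ be the union of the sets $\varphi(\Delta_{2\rho})$ over good $\varphi$ of order at most $n$, so that $O_0=\emptyset$. We show by induction that each component $X$ of $O_n$ meeting $\Delta_{2\rho}$ has diameter at most $3\rho/10$. Among the branches that make up $X$, let $\varphi$ have the least order $m$. Then $f^m(X)$ is connected, contains $\Delta_{2\rho}$, and lies in $\Delta_{2\rho}\cup O_{n-m}$. By induction it lies in $\Delta_{3\rho}$. Hence $X\subset\varphi(\Delta_{3\rho})$, so $\varphi$ is a return and the bound follows. Now let $V$ be the union of $\Delta_\rho$ with the components of $\bigcup_nO_n$ that meet $\Delta_\rho$.
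\end{proof}

Let $S$ be the set of good branches with $\varphi(V)\subset V$. Each $\psi\in S$ maps $\Delta_1$ into $\Delta_{1/4}$ and $\Delta_{3\rho}$ into itself. So if $(f^j\varphi)\psi$ is a return and $f^j\varphi$ has positive order, then $f^j\varphi$ is a return. It follows that $S$ is a semigroup.

Suppose that $\varphi,\psi\in S$, that $\varphi(V)$ meets $\psi(V)$, and that the order $m$ of $\psi$ is less than that of $\varphi$. Then $f^m\varphi\in S$ by Lemma \ref{nice}, and $\varphi=\psi\circ f^m\varphi$. Consequently the indecomposable elements $\varphi_a$, $a\in\cA$, have pairwise disjoint images $\varphi_a(V)$ and generate $S$ freely. For a word $w=a_1\cdots a_n$ put $|w|=n$, $\varphi_w=\varphi_{a_1}\cdots\varphi_{a_n}$ and $\|w\|=\sup_Y|\varphi_w'|$. By Koebe,
\[|\varphi_w'|\asymp\|w\|\ \text{ on }Y,\qquad c\|u\|\|v\|\le\|uv\|\le\|u\|\|v\|,\qquad\|w\|\le20^{-|w|}.\]
The fixed point $x_w$ of $\varphi_w$ lies in $V$. By \eqref{access} these points are dense in $J\cap V$, and $\cA$ has at least two elements.

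A cycle is \emph{captured} if it contains some $x_w$. Every $V$-passage is of the form $x_w$.

\begin{lemma}\label{code}
Captured cycles correspond bijectively to primitive words $w$ up to cyclic rotation. The cycle $\gamma_w$ has multiplier $1/\varphi_w'(x_w)$. The points of $\gamma_w$ fixed by an element of $S$ are the $|w|$ fixed points of the rotations of $w$.
\end{lemma}

\begin{proof}
Let $x$ have period $p$ and be fixed by $\varphi\in S$ of order $kp$. By Lemma \ref{nice}, $\varphi_x=f^{(k-1)p}\varphi$ belongs to $S$, and $\varphi=\varphi_x^k$. So the points fixed by elements of $S$ correspond bijectively to primitive words. If $x$ and $y=f^jx$ are two such points with $0<j<p$, then $\chi=f^j\varphi_x$ and $\psi=f^{p-j}\varphi_y$ belong to $S$, and $\varphi_x=\psi\chi$, $\varphi_y=\chi\psi$. Thus their words are rotations of each other. Conversely, rotating a word moves its fixed point along the cycle.
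\end{proof}

Let $P(s)=\lim\frac1n\log\sum_{|w|=n}\|w\|^s$ be the pressure.

\begin{proposition}\label{bowen}
If $\delta_\infty<\delta$, then the uncaptured cycles have exponent less than $\delta$, $\sum_a\|a\|^{\delta-\e_0}<\infty$ for some $\e_0>0$, and $P(\delta)=0$.
\end{proposition}

\begin{proof}
Uncaptured cycles and the cycles $\gamma_a$, $a\in\cA$, have at most one $V$-passage. Proposition \ref{avoid} gives the first two assertions, so $P$ is continuous near $\delta$. The sets $\varphi_w(V)$ with $|w|=n$ are disjoint and have measure $\asymp\|w\|^\delta$, so $P(\delta)\le0$. If $P(\delta)<0$, then the captured cycles, and hence all of $\cP$, would have exponent less than $\delta$. This is impossible.
\end{proof}

\subsection{Ruelle transfer operators}
From now until the proof of Theorem \ref{iff}, $f$ is non-exceptional and $\delta_\infty<\delta$. For $\Re s>\delta-\e_0$ put
\[e_w=|\varphi_w'|^s\big(\varphi_w'/|\varphi_w'|\big)^{\ell},\qquad\cL_{s,\ell}\,g=\sum_{a\in\cA}e_a\cdot g\circ\varphi_a.\]
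These operators act on $\Lip(Y)$ and depend analytically on $s$. By the Ruelle--Perron--Frobenius theorem for countable systems \cite{MU,PoU}, $1$ is a simple eigenvalue of $\cL_{\delta,0}$ with a positive eigenfunction $h$, and the rest of the spectrum lies in a smaller disc.

\begin{theorem}\label{spec}
For each $\eta_0>0$ there are $\e,C>0$ and $\vartheta<1$ such that
\[\|\cL_{s,\ell}^n\|_{\Lip}\le C(1+|\Im s|+|\ell|)^C\vartheta^n\qquad(n\ge1)\]
whenever $|\Re s-\delta|\le\e$ and $|\Im s|+|\ell|\ge\eta_0$.
\end{theorem}

\section{Non-Local-Integrability and non-concentration}\label{s3}

Fix distinct letters $a_1,a_2$. Let $k_j=\lim_n(\varphi_{a_j}^n-x_{a_j})/\varphi_{a_j}'(x_{a_j})^n$ be their Koenigs maps on $\Delta_1$, and put $\Phi=k_1''/k_1'-k_2''/k_2'$. The use of Ritt's theorem below follows \cite{EvS}; compare also \cite{JX}.

\begin{lemma}\label{nli}
The function $\Phi$ is not identically zero.
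\end{lemma}

\begin{proof}
Let $n_j$ be the order of $\varphi_{a_j}$. The map $k_1^{-1}$ extends to the Poincar\'e function $\Psi$, meromorphic on $\C$, and $f^{n_1}\Psi=\Psi A_1$ with $A_1$ linear and expanding. If $\Phi\equiv0$, then $k_2$ is an affine function of $k_1$. So $f^{n_2}\Psi=\Psi A_2$, where $A_2$ is affine and expanding, with fixed point $k_1(x_{a_2})\ne0$.

Let $\Gamma$ be the group of affine maps $T$ with $\Psi T=\Psi$. It contains $A_1^{n_2}A_2^{-n_1}\neq\mathrm{id}$, and $A_j\Gamma A_j^{-1}\subset\Gamma$. If $\Gamma$ contained no nontrivial translation, it would be abelian with a unique fixed point. Both $A_1$ and $A_2$ would fix that point, which is absurd. So $\Psi$ is periodic. By Ritt's theorem \cite{Ri}, \cite[Lemma 2]{EvS}, a map with a periodic Poincar\'e function is exceptional. Thus $f^{n_1}$ is exceptional, and hence so is $f$.
\end{proof}

By \eqref{access} there is a word $u$ such that $\Phi$ has no zero on $\varphi_u(Y)$. For large $N$ put $u_j=a_j^{N-|u|}u$ and $F_N=\log\varphi_{u_1}'-\log\varphi_{u_2}'$. Then $F_N'\to(\Phi\circ\varphi_u)\varphi_u'$ uniformly on $Y$, so $c\le|F_N'|\le C$ on $Y$ for all large $N$. For a frequency $\xi=b+i\ell$ write
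\[\psi_w=b\log|\varphi_w'|+\ell\arg\varphi_w',\qquad\Theta=\psi_{u_1}-\psi_{u_2}=\Re(\bar\xi F_N).\]

\begin{lemma}\label{ncp}
There is $c_1>0$ such that, for every large $N$, some finite set $\cV$ of words of length $N$ has the following property. For every frequency $\xi\neq0$ and every nonempty word $w$ there are $v,v'\in\cV$ with
\[|\Theta(x)-\Theta(x')|\ge c_1|\xi|\,\|w\|\qquad\text{for all }x\in\varphi_{wv}(Y),\ x'\in\varphi_{wv'}(Y).\]
\end{lemma}

\begin{proof}
Consider the functions $G=(F_N\circ\varphi_w-F_N(\varphi_w(0)))/\|w\|$, for all large $N$ and all $w$. Their derivatives are bounded above and below on compact subsets of $\Delta_1$. Their closure $\mathcal G$ is therefore compact and consists of functions without critical points.

Let $G\in\mathcal G$ and $|\xi|=1$, with $\xi$ real if $J$ lies in a circle. We claim that $\Re(\bar\xi G)$ is not constant on $J\cap V$. Its level sets are smooth curves. If a nonempty relatively open part of $J$ lies in a smooth curve, then $J$ lies in a circle \cite[Corollary 1 and the remark following it]{EvS}. In that remaining case $f$ and the maps $\varphi_w$ are real. So $G$ is real and strictly monotone on $(-1,1)$, and the claim holds again.

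By compactness and the density of the points $x_v$, there are $c_1>0$ and finitely many such points on which every $\Re(\bar\xi G)$ has oscillation at least $3c_1$. Let $\cV$ consist of the initial words of length $N$ of the corresponding periodic sequences. Each of our points lies in a set $\varphi_v(Y)$, $v\in\cV$, of diameter at most $20^{-N}$. The lemma follows for large $N$.
\end{proof}

\section{Spectral bounds for transfer operators}\label{s4}

\subsection{Setup}
Put $p_w=|\varphi_w'|^\delta\,h\circ\varphi_w/h$, so that $\sum_{|w|=n}p_w=1$ and $p_w\asymp\|w\|^\delta$. The normalized operator $\hat\cL_\xi g=h^{-1}\cL_{\delta+ib,\ell}(hg)$ satisfies
\[\hat\cL_\xi^ng=\sum_{|w|=n}p_we^{i\psi_w}g\circ\varphi_w.\]
Let $\mu$ be the probability measure on $Y$ fixed by the dual of $\hat\cL_0$. Then $\hat\cL_0^ng\to\int g\,d\mu$ exponentially fast in $\Lip(Y)$. Put $R=\max(1,|\xi|)$ and $\|g\|_R=\max(\|g\|_\infty,\|\nabla g\|_\infty/R)$. Gradients are understood almost everywhere. By Koebe there is $A\ge1$ such that, for all $w$,
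\[|\nabla p_w|\le Ap_w,\qquad|\nabla\psi_w|\le AR,\qquad|\nabla(p_we^{i\psi_w})|\le ARp_w.\]
This gives the Lasota--Yorke inequality
\begin{equation}\label{LY}
\|\nabla\hat\cL_\xi^ng\|_\infty\le AR\|g\|_\infty+20^{-n}\|\nabla g\|_\infty.
\end{equation}

Fix $N$ so that Lemma \ref{ncp} holds and $20^{-N}A$ is sufficiently small compared with $c_1$. Until the end of Proposition \ref{L2}, a \emph{letter} means a word of length $N$, and $R=|\xi|$ is large. Put $\cM=\hat\cL_\xi^N$ and $Q=\hat\cL_0^N$.

\subsection{Majorants and cancellation}
A pair $(g,H)$ of Lipschitz functions is \emph{admissible} if $H>0$, $|g|\le H$ and $|\nabla g|,|\nabla H|\le4ARH$. For such a pair put
\[M=(QH^2)^{1/2},\qquad H^+=\tfrac12(M+|\cM g|).\]
We have $|\cM g|\le QH\le M$, and differentiation gives $|\nabla\cM g|,|\nabla M|\le2ARM$. Since $H^+\ge M/2$, the pair $(\cM g,H^+)$ is admissible.

\begin{lemma}\label{cancel}
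For each $c_2>0$ there is $\eta\in(0,1)$ with the following property. If $(g,H)$ is admissible and $c_2/R\le\|w\|\le1/(2AR)$, then for some $v\in\cV$ we have $|\cM g|\le(1-\eta)M$ on $\varphi_{wv}(Y)$.
\end{lemma}

\begin{proof}
Take $v,v'$ from Lemma \ref{ncp}, and suppose that the inequality fails at both $x\in\varphi_{wv}(Y)$ and $x'\in\varphi_{wv'}(Y)$. With $G_a=e^{i\psi_a}g\circ\varphi_a$,
\[M^2-|\cM g|^2=\sum_ap_a\big(H^2\circ\varphi_a-|G_a|^2\big)+\sum_ap_a|G_a-\cM g|^2.\]
All terms on the right are nonnegative, and the left side is at most $2\eta M^2$ at $x$ and $x'$. The weights $p_{u_1},p_{u_2}$ are bounded below. So for small $\eta$ we have, at both points,
\begin{equation}\label{align}
G_{u_1}/G_{u_2}=1+O_N(\sqrt\eta),\qquad H\circ\varphi_{u_j}\le2|g\circ\varphi_{u_j}|.
\end{equation}
The points $\varphi_{u_j}(x)$ and $\varphi_{u_j}(x')$ are at distance at most $20^{-N}\|w\|$, and $H$ varies by a factor at most $2$ on the segment between them. Hence
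\[\big|g(\varphi_{u_j}x')/g(\varphi_{u_j}x)-1\big|\le16A\,20^{-N}R\|w\|.\]
Comparing \eqref{align} at the two points gives
\[|e^{i(\Theta(x)-\Theta(x'))}-1|\le O_N(\sqrt\eta)+O(A\,20^{-N}R\|w\|),\]
where the second implied constant is absolute. But $c_1R\|w\|\le|\Theta(x)-\Theta(x')|\le2AR\|w\|\le1$, so the left side is at least $c_1R\|w\|/2$. By the choice of $N$, and since $R\|w\|\ge c_2$, this is a contradiction for small $\eta$.
\end{proof}

\subsection{The iterative argument}

\begin{proposition}\label{L2}
There is $\eta_1>0$ such that, for large $R$ and $n=\lceil\log R\rceil$, we have $\|\cM^ng\|_{L^2(\mu)}\le R^{-\eta_1}\|g\|_R$.
\end{proposition}

\begin{proof}
Let $\|g\|_R\le1$. Starting from $(g,1)$, the construction above gives admissible pairs $(\cM^kg,H_k)$ with $H_k^2=\beta_k\,QH_{k-1}^2$ and $0<\beta_k\le1$. Wherever the conclusion of Lemma \ref{cancel} holds for $(\cM^{k-1}g,H_{k-1})$, we have $\beta_k\le1-\eta/2$.

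Let $\omega_1,\omega_2,\dots$ be random letters with $\mathbb P(\omega\text{ begins with }w)=\int p_w\,d\mu$, and let $X_k=\lim_m\varphi_{\omega_{k+1}\cdots\omega_m}(0)$. The law of $(\omega_1\cdots\omega_n,X_n)$ is $p_w(x)\,d\mu(x)$. Therefore
\begin{equation}\label{FK}
\int|\cM^ng|^2d\mu\le\int H_n^2\,d\mu=\mathbb E\prod_{k=1}^n\beta_k(X_k).
\end{equation}
Given $\omega_1,\dots,\omega_m$, the probability that $\omega_{m+1}=a$ is $\asymp\|a\|^\delta$. In particular it is at least some $c_0>0$ for $a\in\cV$.

For $1\le k\le n$ let $m_k$ be the least $m>k$ with $\|\omega_{k+1}\cdots\omega_m\|\le1/(2AR)$. Then $m_k\le2n$. Put $\tau(a)=-\log\|a\|\geq\log 20$. If $m_k=m$, then
\begin{equation}\label{window}
c\,e^{-\tau(\omega_m)}/R\le\|\omega_{k+1}\cdots\omega_m\|\le1/(2AR).
\end{equation}
Adding a letter on the left divides the norm by at least $20$. So at most $C_1\tau(\omega_m)$ indices $k$ have $m_k=m$, for some constant $C_1$.

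Call $a$ \emph{large} if $\tau(a)>K$. Since $\sum_a\|a\|^{\delta-\e_0}<\infty$, the conditional expectation of $\exp(\e_0\tau(\omega_m)\mathbf 1_{\{\omega_m\text{ large}\}})$ given the earlier letters tends to $1$ uniformly as $K\to\infty$. By Markov's inequality we can fix $K$ so that
\[\mathbb P\Big(\sum_{m\le2n,\ \omega_m\text{ large}}C_1\tau(\omega_m)>n/2\Big)\le e^{-cn}.\]
Call $m$ a \emph{trial} if $\omega_m$ is not large and $m=m_k$ for some $k\le n$. Outside the event above there are at least $n/(2C_1K)$ trials.

At a trial $m$ take the least $k$ with $m_k=m$. By \eqref{window}, Lemma \ref{cancel} applies to $(\cM^{k-1}g,H_{k-1})$ and $w=\omega_{k+1}\cdots\omega_m$, with $c_2=ce^{-K}$, and provides a letter $v\in\cV$. The trial \emph{succeeds} if $\omega_{m+1}=v$, and then $\beta_k(X_k)\le1-\eta/2$. Different trials use different $k$. Whether $m$ is a trial, and the letter $v$, depend only on $\omega_1,\dots,\omega_m$. So if $T_m$ and $S_m$ count the trials and the successes up to $m$, then $(1-\eta/2)^{S_m}(1-c_0\eta/2)^{-T_m}$ is a supermartingale. Hence \eqref{FK} is at most $e^{-cn}+(1-c_0\eta/2)^{n/(2C_1K)}$.
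\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}]
Let $R$ be large, $\|g\|_R\le1$ and $n_1=N\lceil\log R\rceil$. For some $\vartheta_0<1$,
\[\|\hat\cL_\xi^{n_1+m}g\|_\infty\le\big\|\hat\cL_0^m|\hat\cL_\xi^{n_1}g|\big\|_\infty\le R^{-\eta_1}+CR\vartheta_0^m.\]
Take $m$ to be a large multiple of $\log R$, and apply \eqref{LY} for $m$ more steps. We obtain $\eta_2,C_2>0$ such that $\|\cL_{\delta+ib,\ell}^n\|_R\le CR^{-\eta_2}$ for all $n\ge C_2\log R$.

To leave the line $\Re s=\delta$, fix $\xi=b+i\ell$ and $n=\lceil2C_2\log R\rceil$. On the disc $|s-\delta-ib|\le\e_0/2$ we have $\|\cL_{s,\ell}^k\|_R\le Ce^{Ck}$ for all $k$. The subharmonic function $\log\|\cL_{s,\ell}^n\|_R$ is thus at most $C\log R$ on this disc, and at most $C-\eta_2\log R$ on its vertical diameter. By the two-constants theorem it is at most $-\frac12\eta_2\log R$ when $\Im s=b$ and $|\Re s-\delta|\le\e$, with $\e$ independent of $\xi$. Writing an arbitrary exponent as $jn+k$ with $k<n$ proves the theorem for large $R$.

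The remaining frequencies form a compact set. By upper semicontinuity of the spectrum it suffices to show that $\hat\cL_\xi$ has spectral radius less than $1$ for each $\xi\ne0$. If not, then by \eqref{LY} and Hennion's theorem \cite{He} there is $g\neq0$ with $\hat\cL_\xi g=zg$ and $|z|=1$. From $|g|\le\hat\cL_0^n|g|\to\int|g|\,d\mu$ we see that $|g|=\|g\|_\infty$ on the support $X$ of $\mu$. As $\varphi_a(X)\subset X$, equality in the triangle inequality gives $e^{i\psi_a}g\circ\varphi_a=zg$ on $X$ for all $a$. Then $\hat\cL_{k\xi}^ng^k=z^{kn}g^k$ on $X$ for all $k,n\geq1$. For large $k$ this contradicts the case already proved.
\end{proof}

\section{Zeta functions and counting estimates}\label{s5}

\begin{proof}[Proof of Theorem \ref{zeta}]
By Proposition \ref{bowen}, the factors of $\zeta(s,\ell)$ from uncaptured cycles have a bounded analytic logarithm on a half plane $\Re s>\delta-\e$, uniformly in $\ell$. By Lemma \ref{code}, the logarithm of the product of the other factors is $\sum_nZ_n(s,-\ell)/n$ for $\Re s>\delta$, where
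\[Z_n(s,\ell)=\sum_{|w|=n}e_w(x_w).\]

We use a form of Ruelle's argument (cf.\ \cite{PS}). Let $\sigma=\Re s$ be close to $\delta$, so that $P(\sigma)$ is close to $0$, and put $R=1+|\Im s|+|\ell|$. Write $w=uv$ with $|u|=m=\lfloor n/2\rfloor$. We have $|x_w-x_u|\le20^{-m}$, $\|e_w\|_{\Lip}\le CR\|w\|^\sigma$ and $\sum_ve_{uv}=\cL_{s,\ell}^{n-m}e_u$. Thus, with $\vartheta<1$ a constant that may increase from line to line,
\begin{equation}\label{ruelle}
Z_n(s,\ell)=\sum_{|u|=m}(\cL_{s,\ell}^{n-m}e_u)(x_u)+O(R\vartheta^n).
\end{equation}
Outside any fixed neighbourhood of $(s,\ell)=(\delta,0)$, Theorem \ref{spec} now gives $|Z_n|\le CR^C\vartheta^n$ for $\sigma$ close enough to $\delta$.

For $\ell=0$ and $s$ near $\delta$, perturbation theory gives $\cL_{s,0}^kg=\Lambda(s)^k\mu_s(g)h_s+O(\vartheta^k\|g\|_{\Lip})$. Here $\Lambda(s)$ is the leading eigenvalue, and the eigenfunction $h_s$ and the eigenfunctional $\mu_s$ satisfy $\mu_s(h_s)=1$. Since $\|h_s\circ\varphi_u-h_s(x_u)\|_{\Lip}=O(20^{-m})$,
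\[\sum_{|u|=m}h_s(x_u)\mu_s(e_u)=\mu_s(\cL_{s,0}^mh_s)+O(\vartheta^n)=\Lambda(s)^m+O(\vartheta^n).\]
So \eqref{ruelle} gives $Z_n(s,0)=\Lambda(s)^n+O(\vartheta^n)$, and $(1-\Lambda(s))\zeta(s,0)$ is analytic and non-vanishing near $\delta$. Finally $\Lambda=e^P$ on the real axis, so $\Lambda(\delta)=1$ and $\Lambda'(\delta)\le-\log20$. The pole is therefore simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After decreasing $\e$, the preceding proof and Cauchy's estimate show that
\[-\frac{\zeta'}{\zeta}(s,\ell)=\sum_{\gamma,\,k\ge1}\frac{\hol(\gamma)^{k\ell}\log|\lambda(\gamma)|}{|\lambda(\gamma)|^{ks}}\]
continues to $\Re s\ge\delta-\e$ as $\mathbf 1_{\ell=0}/(s-\delta)+O(R^C)$. For $0<y<1/2$ take a smooth cutoff $0\le F\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[1+y,\infty)$, with $F^{(j)}=O_j(y^{-j})$. Its Mellin transform is $O_j(y^{-j}|s|^{-j})$ in vertical strips of $\Re s>0$. Mellin inversion and a shift of the contour give
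\begin{multline*}
\sum_{\gamma,\,k\geq1}\hol(\gamma)^{k\ell}\log|\lambda(\gamma)|\,F\big(|\lambda(\gamma)|^k/t\big)\\
=\mathbf 1_{\ell=0}\frac{t^\delta}{\delta}+O\big(yt^\delta+(1+|\ell|)^Cy^{-C}t^{\delta-\e}\big).
\end{multline*}
For $\ell=0$ the terms are positive, so the same error bounds the total size of the terms with $t\le|\lambda(\gamma)|^k\le(1+y)t$. We may thus replace $F$ by a sharp cutoff. Take $y$ to be a small negative power of $t$, discard the terms with $k\ge2$, and sum by parts. For some $\e'>0$,
\[\sum_{|\lambda(\gamma)|<t}\hol(\gamma)^\ell=\mathbf 1_{\ell=0}\Li(t^\delta)+O\big((1+|\ell|)^Ct^{\delta-\e'}\big).\]
The case $\ell=0$ is (1). The Erd\H os--Tur\'an inequality, with $|\ell|$ up to a small power of $t$, gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
Assume (1) and take $B=\Delta_2$. Apply Proposition \ref{avoid} to a relatively compact open subset of $U$ meeting $J$. It gives $N_t-N_t(U,B)=O(t^{\delta-\e})$, so (2) follows from Theorem \ref{main}.

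Assume (2). Carry out the construction of \S\ref{induce} with $\Delta_4\subset B$, fix a letter $a$, and take $U=\varphi_a(V)$. The cycles not counted by $N_t(U,B)$ have exponent less than $\delta$. By Lemma \ref{code} they include all uncaptured cycles and all $\gamma_{a'}$ with $a'\in\cA\setminus\{a\}$. Hence $\Sigma=\sum_{a'\in\cA}\|a'\|^\sigma<\infty$ for some $\sigma<\delta$. For small $r$ every point $x_w$ is $r$-thick, so $\nu_r(\gamma_w)\ge|w|$ for primitive $w$. Therefore
\[\sum_{\gamma_w\in\cP(r,\kappa)}|\lambda(\gamma_w)|^{-\sigma-\e}\le\sum_n(\Sigma e^{-\e/\kappa})^n.\]
Taking $\e<\delta-\sigma$ and then $\kappa$ small proves (1).
\end{proof}

\section{The critical exponent at infinity}\label{s6}

The first three subsections prove the three parts of Theorem \ref{classes}.

\subsection{Topological Collet--Eckmann maps}
By \cite{PRS}, this condition is equivalent to each of the following, for some $\chi>0$.
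\begin{itemize}
\item For some $r_1>0$, all components of $f^{-n}(B(x,r_1))$, $x\in J$, $n\geq1$, have diameter at most $e^{-\chi n}$.
\item Every cycle of period $p$ has $|\lambda(\gamma)|\ge e^{\chi p}$.
\end{itemize}
Fix $\e>0$. By the second property it suffices to find $r,\kappa$ such that, for large $p$, at most $e^{2\e p}$ cycles of period $p$ belong to $\cP(r,\kappa)$. Such a cycle has at most $C\kappa p$ thick points.

Let $L$ be large. No point of $\cC$ is periodic, so there is $\eta_0>0$ such that an orbit comes within $\eta_0$ of a given point of $\cC$ at most once in $L$ steps. Choose $\eta_1<\eta_0$, smaller than the distance from $J$ to the other critical points, so that $f$ is injective on $B(x,3\eta_1)$ whenever $x\in J$ and $\dist(x,\cC)\ge\eta_0$. By the first property we can choose $\eta$ and then $r$, both small, so that all pullbacks of balls centred on $J$ of radius $3\eta$, respectively $r$, have diameter less than $\eta_1$, respectively $\eta$. Fix a finite $\eta$-net in $J$.

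Let $x_0,x_{-1},\dots$ run backwards along $\gamma$. Starting at time $0$, we make a record as follows. If $x_{-i}$ is $r$-thick, record a net point near it and move back one step. Otherwise some pullback of $B(x_{-i},r)$ along $\gamma$, say of order $n$, contains a point $c\in\cC$. Record $(c,n)$ and move back $n$ steps. In this case $x_{-i-n+j}$ is within $\eta$ of $f^j(c)$ for $0\le j\le n$. Also $n\le Cp$, because $1<|\lambda(\gamma)|\le C^p\dist(x_{-i-n},c)\le C^pe^{-\chi n}$. Stop on reaching or passing time $-p$.

There are at most $C\kappa p$ moves of the first kind and $\#\cC\,(p/L+1)+1$ of the second. If $L$ is large and then $\kappa$ is small, there are at most $e^{\e p}$ records for large $p$. Each record determines points $y_i\in J$ within $\eta$ of $x_{-i}$, $0\le i<p$.

Fix a record and one cycle $(x_{-i})$ producing it. Choose $z\in J\cap B(y_0,\eta)$ outside the forward orbits of the critical points. Any starting point with this record lies in $B(z,2\eta)$, and in a component $W$ of $f^{-p}(B(z,3\eta))$. For large $p$ we have $W\Subset B(z,3\eta)$. By Rouch\'e's theorem $W$ contains at most as many fixed points of $f^p$ as points of $f^{-p}(z)$. Each of the latter gives a backward orbit of $z$ that stays within $3\eta_1$ of $x_{-i}$ for $i<p$. Such an orbit can branch only at the last step or when $\dist(x_{-i},\cC)<\eta_0$. So there are at most $(\deg f)^{\#\cC(p/L+1)+1}\le e^{\e p}$ of them, as required.\qed

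\subsection{Geometrically finite maps}
Let $Z$ be the finite, forward invariant set in which the postcritical closure meets $J$. Its periodic points are repelling or parabolic \cite{Mc}. Let $\Omega$ be a union of small discs about the points of $Z$. An orbit segment in $\Omega$ follows an orbit in $Z$, and a cycle contained in $\Omega$ is contained in $Z$. For small $r$, every point of a cycle outside $\Omega$ is $r$-thick. Cut each cycle not contained in $Z$ at all its points outside $\Omega$, and let $\mathcal E$ be the set of arcs so obtained.

Apart from finitely many, these arcs have the form $\theta=\chi\circ g^k\circ\psi$ on $B_i$. Here $g$ is the local inverse of a fixed iterate of $f$ at a periodic point $z\in Z$, with multiplier $1$ if $z$ is parabolic, and $\chi,\psi$ are branches of bounded order. The branch $\psi$ sends the cut point into a fixed compact subset of $J\setminus\{z\}$ near $z$. If the balls $B_i$ are small, $\psi(B_i)$ therefore lies in a linearization domain or a repelling petal. So there are boundedly many arcs for each $k$.

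For large $k$ the branch $\chi$ takes values near one of finitely many iterated preimages of $z$. If $m$ is the local degree there, then $|\chi'|\asymp\dist(\cdot,z)^{1/m-1}$. If $z$ is repelling, $|\theta'|$ decays exponentially in $k$. If $z$ is parabolic with $p$ petals, then in Fatou coordinates we find $\dist(g^k\psi,z)\asymp k^{-1/p}$ and $|(g^k\psi)'|\asymp k^{-1-1/p}$. Hence $|\theta'|\asymp k^{-1-1/(mp)}$.

Moreover $\delta(1+1/(mp))>1$, which is the petal bound of \cite{Mc}. Indeed, for a small disc $B$ meeting $J$ in the petal, the sets $\chi g^k(B)$ are disjoint and have $\m$-measure $\asymp k^{-\delta(1+1/(mp))}$. It follows that $\Sigma=\sum_{\mathcal E}|\theta'(z_i)|^\sigma<\infty$ for some $\sigma<\delta$. A cycle in $\cP(r,\kappa)$ is cut into at most $\kappa\log|\lambda(\gamma)|$ arcs. By Lemma \ref{cut} the sum of $|\lambda(\gamma)|^{-\sigma-\e}$ over these cycles is at most $C+\sum_j(C\Sigma e^{-\e/\kappa})^j$. This is finite for small $\kappa$, so $\delta_\infty\le\sigma$.\qed

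\subsection{Summable maps}
We use Przytycki's shrinking neighbourhoods \cite{Pr2}, and a decomposition of backward orbits in the spirit of \cite{GS}. Assume $\cC\ne\emptyset$. Since $D_n>0$, no point of $\cC$ lands on a critical point. Let $\sigma_n$ be a small constant multiple of $D_n^{-\alpha}$, so that $t_n=\prod_{j\le n}(1-\sigma_j)\ge1/2$ for all $n$. Put $E_n=\sigma_nD_n$ and $s_0=\alpha q_*/(1-\alpha)$. Then $\sum_nE_n^{-s_0/q_*}<\infty$, and $s_0<\delta$ by the hypothesis on $\alpha$.

We will choose $K$ large, then $L$ large, then $r_0$ small, and finally $\kappa$ small. The constants $c,C$ are independent of these. Let $d(x)=\dist(x,\cC)$, and let $q(x)$ be the local degree at a nearest point of $\cC$.

\smallskip
\noindent\textbf{Step 1: decomposing a backward orbit.}
Let $x_0,\dots,x_{-p}$ be a backward orbit in $J$ in which only $x_0$ may be critical. For $x=x_{-i}$, $i<p$, and $1\le n\le p-i$, let $R_n$ be the radius of the largest ball about $x$ on which the branch of order $n$ along the orbit is defined. Put
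\begin{gather*}
r(x)=\min\big(r_0,\min_nR_n/t_n\big),\qquad d_-(x)=\min(r(x),d(x)),\\
a(x)=r(x)\max(r(x),d(x))^{q(x)-1},\qquad b(x)=d(x)^{q(x)}.
\end{gather*}
Considering $r(x)\ge d(x)$ and $r(x)<d(x)$ separately gives
\begin{equation}\label{ab}
a(x)/b(x)\le\big(r(x)/d_-(x)\big)^{q_*}.
\end{equation}
If $r(x)=r_0$ we make a \emph{free step} to $y=x_{-i-1}$. Otherwise we take $n$ attaining the minimum and make a \emph{block} of length $n$ to $y=x_{-i-n}$.

In a block, the branch $\varphi$ of order $n-1$ is defined on $B(x,r(x)t_{n-1})$. There is a point $w$ at distance $r(x)t_n$ from $x$ such that the branch of order $n$, continued along $[x,w]$, ends at a critical point $c'$. Then $w=f^n(c')$ is close to $J$, so $c'\in\cC$. Apply the Koebe growth theorem based at $w$, in a chart where an omitted point far from $f(c')$ is at infinity. It shows that $\varphi([x,w])$ lies within $C\sigma_n^{-1}r(x)|\varphi'(w)|$ of $f(c')$. Also
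\[|\varphi'(w)|\le|f'(w)|/D_n\le C\max(r(x),d(x))^{q(x)-1}/D_n.\]
So this path lies within $Ca(x)/E_n\le Cr_0$ of $f(c')$. Hence $y$ is close to $c'$, and
\begin{equation}\label{block}
b(y)\le Ca(x)/E_n.
\end{equation}
The data $x,c',n$ determine $\varphi$ by continuation from $w$, so they determine $y$ up to $\deg f$ choices. If $d(x)\le Cr_0^{1/q_*}$, then $f^n(c')$ is close to $\cC$, and so $n\ge L$ when $r_0$ is small. By \eqref{block} this applies whenever $x$ is the end of a block.

For a step of either kind, of length $n$, the image of $B(x,r(x)/2)$ contains the ball about $y$ of radius $cr(x)/|(f^n)'(y)|$. This ball contains no critical point, and all remaining branches are defined on it. Therefore
\begin{equation}\label{deriv}
|(f^n)'(y)|\ge c\,r(x)/d_-(y),
\end{equation}
where $c$ must be replaced by $cr_0$ if $r(y)=r_0$.

\smallskip
\noindent\textbf{Step 2: moving the base point to $\cC$.}
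Let $\gamma$ have period $p$, and let $y_0\in\gamma$ minimize $b$. Suppose first that $d(y_0)>r_0/K$. Applying \eqref{block} to arbitrarily long backward orbits along $\gamma$ shows that every point of $\gamma$ is $r$-thick, for some $r$ depending only on $r_0$ and $K$. Such a cycle is not in $\cP(r,\kappa)$ for small $\kappa$.

So let $d(y_0)\le r_0/K$, and let $c_*\in\cC$ be nearest to $y_0$. Let $\bar r$ be $r(y_0)$, computed for the backward orbit of length $p$ along $\gamma$. We claim that $\bar r\ge Kd(y_0)$. This is clear if $\bar r=r_0$. Otherwise a block of length $n\ge L$ starts at $y_0$. The minimality of $b(y_0)$ and \eqref{block} give $a(y_0)/b(y_0)\ge E_n/C$, and \eqref{ab} proves the claim for large $L$.

The branch $\theta$ of order $p$ along $\gamma$ is defined on $B(y_0,\bar r/2)$ and omits $c_*$. By \eqref{omit} it contracts $B(y_0,\bar r/4)$ into $B(y_0,Cd(y_0))$. Hence $y_0$ is $\bar r/4$-thick, and $|\theta'(c_*)|\asymp|\lambda(\gamma)|^{-1}$. The data $c_*,p,\theta(c_*)$ determine $\gamma$. Indeed, for two cycles with the same data the two maps $\theta$ agree near $c_*$, and the one with the larger $\bar r$ then fixes both base points.

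Apply Step 1 to the orbit $x_{-i}=f^{p-i}\theta(c_*)$. We obtain a chain of steps $z_0=c_*,z_1,\dots,z_k=\theta(c_*)$. We have $r(z_0)\ge\bar r/8\ge d(z_k)$ and $q(z_k)=q(z_0)$. Define $r(z_k)=r(z_0)$. Then $a(z_k)=a(z_0)$, and \eqref{deriv} holds for the last step too. Multiply \eqref{deriv} along the chain. By \eqref{ab},
\[\prod_{j<k}\frac{r(z_j)}{d_-(z_{j+1})}=\prod_{j=1}^k\frac{r(z_j)}{d_-(z_j)}\ge\prod_{j<k}\Big(\frac{a(z_j)}{b(z_{j+1})}\Big)^{1/q_*}.\]
For a free step, $a(z_j)/b(z_{j+1})$ is bounded below in terms of $r_0$. If there are $F$ free steps, \eqref{block} thus gives
\begin{equation}\label{mult}
|\lambda(\gamma)|\ge c\,C(r_0)^{-F}\prod_{\text{blocks}}(cE_n)^{1/q_*}.
\end{equation}

\smallskip
\noindent\textbf{Step 3: free steps give thick points.}
Suppose that a free step starts at $x_{-i}$. Put $\psi=f^{p-i}\theta$ and $y=\psi(y_0)\in\gamma$. If $\bar r|\psi'(y_0)|\ge r_0$, then $y$ is $cr_0$-thick by Koebe. Otherwise $\psi([y_0,c_*])\subset B(y,Cr_0/K)\subset B(y,r_0/10)$. The branch of order $p-i$ on $B(x_{-i},r_0/2)$ then sends $y$ to $y_0$, and it omits $c_*$. By \eqref{omit} it maps $B(y,r_0/5)$ into $B(y_0,Cd(y_0))\subset B(y_0,\bar r/4)$, so $y$ is $r_0/5$-thick. Hence $F\le\nu_r(\gamma)$ for $r\le cr_0$.

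\smallskip
\noindent\textbf{Step 4: summation.}
For $\gamma\in\cP(r,\kappa)$ we have $|\lambda(\gamma)|^{-\e}\le e^{-\e F/\kappa}$. The cycle is determined by $c_*$ and the chain, with boundedly many choices for each free step and for each block of given length. Every block of length less than $L$ immediately follows a free step, and we group it with that step. By \eqref{mult},
\[\sum_{\gamma\in\cP(r,\kappa)}|\lambda(\gamma)|^{-s_0-\e}\le C\sum_{j\ge0}\Big(C\sum_{n\ge L}E_n^{-s_0/q_*}+C(r_0)e^{-\e/\kappa}\Big)^j.\]
This is finite when $L$ is large and $\kappa$ is small. Thus $\delta_\infty\le s_0$.\qed

\subsection{Proof of Proposition \ref{false}}
Let $\mathcal U_n$ be the set of $c\in\partial\mathbf M$ for which $z^2+c$ has a cycle of period greater than $n$ with $1<|\lambda|<2$. It is relatively open, so by Baire's theorem it suffices to show that it is dense.

A disc $W$ meeting $\partial\mathbf M$ contains points outside $\mathbf M$ and centres of hyperbolic components of arbitrarily large period. It therefore contains infinitely many boundary points of one component of period $p>n$. At all but finitely many of them there is a periodic orbit of exact period $p$ whose multiplier has modulus $1$ and is different from $1$. This orbit persists under perturbation. Misiurewicz parameters are dense in $\partial\mathbf M$ and have only repelling periodic orbits in $\C$. Those sufficiently close to such a boundary point belong to $\mathcal U_n\cap W$.\qed

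\begin{thebibliography}{GSw}
\bibitem[ARW]{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Spectral gaps and Fourier decay for self-conformal measures in the plane}, arXiv:2407.11688.
\bibitem[AM]{AM} A. Avila and C. G. Moreira, \emph{Statistical properties of unimodal maps: the quadratic family}, Ann. of Math. 161 (2005).
\bibitem[DU]{DU} M. Denker and M. Urba\'nski, \emph{On Sullivan's conformal measures for rational maps of the Riemann sphere}, Nonlinearity 4 (1991).
\bibitem[Do]{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).
\bibitem[EvS]{EvS} A. Eremenko and S. van Strien, \emph{Rational maps with real multipliers}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem[GS]{GS} J. Graczyk and S. Smirnov, \emph{Non-uniform hyperbolicity in complex dynamics}, Invent. Math. 175 (2009).
\bibitem[GSw]{GSw} J. Graczyk and G. \'Swi\c atek, \emph{Harmonic measure and expansion on the boundary of the connectedness locus}, Invent. Math. 142 (2000).
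\bibitem[He]{He} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).
\bibitem[JX]{JX} Z. Ji and J. Xie, \emph{Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics}, Forum Math. Pi 11 (2023).
\bibitem[LPS]{LPS} J. Li, W. Pan and P. Sarkar, \emph{Exponential mixing of frame flows for geometrically finite hyperbolic manifolds}, arXiv preprint (2023).
\bibitem[LZ]{LZ} Z. Li and T. Zheng, \emph{Prime orbit theorems for expanding Thurston maps}, arXiv:2312.05514, 2312.06688 and 2312.06687.
\bibitem[Ly]{Ly} M. Lyubich, \emph{Almost every real quadratic map is either regular or stochastic}, Ann. of Math. 156 (2002).
\bibitem[LM]{LM} M. Lyubich and J. Milnor, \emph{The Fibonacci unimodal map}, J. Amer. Math. Soc. 6 (1993).
\bibitem[MU]{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph directed Markov systems}, Cambridge Univ. Press, 2003.
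\bibitem[Mc]{Mc} C. McMullen, \emph{Hausdorff dimension and conformal dynamics II: geometrically finite rational maps}, Comment. Math. Helv. 75 (2000).
\bibitem[Mi]{Mi} J. Milnor, \emph{Dynamics in one complex variable}, Princeton Univ. Press, 2006.
\bibitem[Na]{Na} F. Naud, \emph{Expanding maps on Cantor sets and analytic continuation of zeta functions}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem[OW]{OW} H. Oh and D. Winter, \emph{Prime number theorems and holonomies for hyperbolic rational maps}, Invent. Math. 208 (2017).
\bibitem[PS]{PS} M. Pollicott and R. Sharp, \emph{Exponential error terms for growth functions on negatively curved surfaces}, Amer. J. Math. 120 (1998).
\bibitem[PoU]{PoU} M. Pollicott and M. Urba\'nski, \emph{Asymptotic counting in conformal dynamical systems}, Mem. Amer. Math. Soc. 271 (2021).
\bibitem[Pr1]{Pr1} F. Przytycki, \emph{Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc. 119 (1993).
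\bibitem[Pr2]{Pr2} F. Przytycki, \emph{Iterations of holomorphic Collet--Eckmann maps: conformal and invariant measures}, Trans. Amer. Math. Soc. 350 (1998).
\bibitem[PRL]{PRL} F. Przytycki and J. Rivera-Letelier, \emph{Statistical properties of topological Collet--Eckmann maps}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
\bibitem[PRS]{PRS} F. Przytycki, J. Rivera-Letelier and S. Smirnov, \emph{Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps}, Invent. Math. 151 (2003).
\bibitem[PU]{PU} F. Przytycki and M. Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, Cambridge Univ. Press, 2010.
\bibitem[Ri]{Ri} J. F. Ritt, \emph{Periodic functions with a multiplication theorem}, Trans. Amer. Math. Soc. 23 (1922).
\bibitem[RL]{RL} J. Rivera-Letelier, \emph{A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems 27 (2007).
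\bibitem[ST]{ST} B. Schapira and S. Tapie, \emph{Regularity of entropy, geodesic currents and entropy at infinity}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
\bibitem[Sm]{Sm} S. Smirnov, \emph{Symbolic dynamics and Collet--Eckmann conditions}, Internat. Math. Res. Notices (2000), no.~7.
\end{thebibliography}

\end{document}
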